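# Bounded-degree dichotomies for complex partition functions, and the degree-three conjecture of Dyer and Greenhill

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thurley proved that the partition function of a Hermitian $q\times q$ matrix with positive vertex weights is either polynomial-time computable or #P-hard. We show that the hard cases remain hard on oriented graphs of maximum degree at most $2q^6$ and arbitrarily large girth, and that degree $\Omega(q^3)$ can be necessary. We prove a bounded-degree dichotomy for all complex-weighted counting constraint satisfaction problems, with a degree bound depending only on the domain size. For nonnegative symmetric matrices we show that degree three suffices, as Dyer and Greenhill conjectured for $0/1$ matrices.

## 1. Introduction

A *model* consists of a set $D$ of size $q\ge2$, a finite family $\mathcal F$ of functions $f:D^{r}\to\overline{\mathbb Q}$ of arities $r\ge1$, and positive algebraic weights $w_x$ for $x\in D$. An instance is a set of variables with a list of constraints $f(v_1,\dots,v_r)$, where $f\in\mathcal F$. Its partition function is
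$$Z=\sum_{\sigma}\ \prod_v w_{\sigma(v)}\prod_{\text{constraints}} f(\sigma(v_1),\dots,\sigma(v_r)).$$
The *degree* of a variable is the number of argument positions it occupies. When $\mathcal F$ is a single matrix $A$, instances are directed multigraphs and we write $Z_{A,w}$.

### Previous results

Thurley [T] proved a decidable dichotomy between polynomial time and #P-hardness for Hermitian $A$. A gap in that proof was repaired in [GCD]. Cai and Chen [CC] proved a dichotomy for every $\mathcal F$, with $w=1$. Liu and Meng [LM] recently showed that its criterion is decidable and reduces to a single condition. These hardness results allow unbounded degrees.

Bounded-degree dichotomies are known on the Boolean domain [CLX] and for a single *symmetric* matrix. The latter are due to Dyer and Greenhill [DG] for $0/1$ entries, Govorov, Cai and Dyer [GCD] for nonnegative entries, and Cai and Govorov [CG] for complex entries. In these three theorems the degree bound depends on the matrix.

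Dyer and Greenhill conjectured that degree 3 suffices for $0/1$ matrices. Even the existence of a universal bound, for $0/1$ or nonnegative matrices, is stated as open in [GCD]. Xia showed that complex symmetric matrices admit no universal bound unless #P is contained in polynomial time (see [GCD, §3]).

### New results

A *gadget* is an instance with distinguished variables, its *terminals*. Its *signature* is the function of the terminal values obtained by summing over the other variables. The weights of terminals are omitted.

A nonnegative matrix is *block-rank-one* if any two rows are proportional or have disjoint supports. This property passes to submatrices. It is unaffected by transposition, by positive entrywise powers, and by repeating or positively rescaling rows and columns.

Extending the terminology of [DR, CCL16], call a model *balanced* if $|g|$ is block-rank-one for every signature $g$ and every split of its terminals into row and column terminals. Here $|g|$ is the entrywise modulus. Equivalently, every signature satisfies
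$$g(x,y)\,g(x',y)\,\Big(|g(x,y)g(x',y')|^2-|g(x,y')g(x',y)|^2\Big)=0 \tag{1}$$
for all row tuples $x,x'$ and column tuples $y,y'$.

Let $N$ be the number of variables plus constraints. Call an algorithm *fast* if it runs in time $2^{O(N^{1-\varepsilon})}$ for some $\varepsilon>0$. Write $\mathsf P\preceq\mathsf P'$ if $\mathsf P$ has a polynomial-time Turing reduction to $\mathsf P'$, and a fast algorithm for $\mathsf P'$ yields one for $\mathsf P$. Polynomial-time reductions with linear-size queries qualify.

Call a problem **hard** if #3SAT $\preceq$ that problem. In particular, hard problems are #P-hard. We use this time scale because [SH] reports that #ETH has been refuted.

**Theorem 1.** *Balance is decidable. For a balanced model, $Z$ is computable in polynomial time. For an unbalanced model, $Z$ is hard on instances of maximum degree at most $\Delta(q)$, where $\Delta(q)$ depends only on $q$. If $\mathcal F$ is closed under complex conjugation, degree $2q^6$ suffices.*

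**Theorem 2.** *(a) Let $A$ be a Hermitian $q\times q$ matrix with $(A,w)$ unbalanced. For every $\ell$, $Z_{A,w}$ is hard on orientations of simple graphs of maximum degree at most $2q^6$ and girth at least $\ell$.*

*(b) For $q=24n+11$, $n\ge1$, there is an unbalanced Hermitian model whose partition function is polynomial-time computable on all digraphs of maximum degree less than $(6n+1)(6n+2)(6n+3)\sim q^3/64$.*

**Theorem 3.** *Let $A$ be symmetric, nonnegative and not block-rank-one. For every $w$ and $\ell$, $Z_{A,w}$ is hard on simple bipartite graphs of maximum degree at most 3 and girth at least $\ell$.*

Block-rank-one symmetric matrices are tractable [BG, GCD], so Theorem 3 settles the Dyer–Greenhill conjecture and its weighted version.

The hardness statements and Theorem 2(b) are the new results. For $w=1$, the tractable class and its decidability are those of [CC, LM]. We include short proofs of these two parts because our criterion has a different form and allows vertex weights. The general bound $\Delta(q)$ is very large, and we do not determine the optimal Hermitian exponent between 3 and 6.

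## 2. Simulation in tensor networks

Let $U$ be a finite-dimensional space with a nondegenerate symmetric bilinear form, and let $\mathcal T$ be a finite set of tensors over $U$. All these data are algebraic.

A *network* consists of copies of tensors from $\mathcal T$, its nodes, with some pairs of legs contracted using the form. Its value is a tensor on the remaining legs. We identify two-leg tensors with operators and allow bare wires, which represent the identity. $\operatorname{Holant}(\mathcal T)$ is the problem of evaluating closed networks. Its size parameter $N$ is the number of nodes.

A set $\mathcal S$ of complex tensors of the same arity is **simulable** if some algorithm, given $m\ge1$, lists in time $m^{O(1)}$ networks over $\mathcal T$ and their values $g_i$ such that
$$f^{\otimes m}\in\operatorname{span}_i\{g_i^{\otimes m}\}\qquad\text{for all }f\in\mathcal S .$$
A tensor is simulable if its singleton is. If $f$ has $n$ entries, we record $f^{\otimes m}$ as the vector of degree-$m$ monomials in these entries. This vector has length at most $(m+1)^n$. So linear algebra on such vectors takes polynomial time, and lists can be pruned to length $(m+1)^n$.

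**Lemma 4.**

(a) *Network values are simulable. Simulability is preserved by subsets, finite unions, taking all scalar multiples, and Zariski closure, hence also by limits.*

(b) *Filling the nodes of a fixed network in all ways from given simulable sets produces a simulable set.*

(c) *Let $*$ be an associative bilinear product defined by a fixed network, such as composition of operators. The semigroup generated by a simulable set is simulable.*

(d) *If $f_1,\dots,f_k$ are algebraic and simulable, then $\operatorname{Holant}(f_1,\dots,f_k)\preceq\operatorname{Holant}(\mathcal T)$.*

*Proof.* (a) Membership of $f^{\otimes m}$ in a given subspace is a system of homogeneous polynomial equations in $f$. The other claims are immediate.

(b) The $m$-th tensor power of the value is multilinear in the $m$-th tensor powers of the inserted tensors. Insert all combinations from their lists.

(c) Start with the list $(g_i)$. Whenever $h$ is in the current list and $(h*g_i)^{\otimes m}$ is outside the current span, add $h*g_i$. This stops after at most $(m+1)^n$ additions, so network sizes and bit lengths stay polynomial. Since $(f*g)^{\otimes m}$ is bilinear in $f^{\otimes m}$ and $g^{\otimes m}$, the final span contains the $m$-th tensor power of every product.

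(d) We use block interpolation [Cu]. Divide the occurrences of each $f_j$ into at most $\lceil N/b\rceil$ blocks of size at most $b$. In a block of size $m$, substitute $f_j^{\otimes m}=\sum_i c_ig_i^{\otimes m}$. This gives $(b+1)^{O(\lceil N/b\rceil)}$ queries of size $Nb^{O(1)}$. With $b=N$ it is a polynomial-time reduction. With $b=\lceil N^\delta\rceil$ and $\delta>0$ small enough, it transfers a fast algorithm. ∎

Write $z^{\circ s}$ for an entrywise power.

**Lemma 5.**

(a) *Let $\varphi:\mathbb C^*\to\mathbb C^*$ be a homomorphism, set $\varphi(0)=0$, and apply $\varphi$ entrywise. If a polynomial $p$ with $r$ monomials vanishes at $z^{\circ s}$ for $s=1,\dots,r$, then $p(\varphi(z))=0$.*

(b) *The inverses of the invertible operators in a simulable set form a simulable set. If $M\oplus0$ is simulable and $M$ is invertible, then $M^{-1}\oplus0$ is simulable.*

(c) *Every real power of a simulable positive definite operator is simulable.*

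(d) *If a simulable set contains operators $X_j=I+\varepsilon_jH+o(\varepsilon_j)$ with $\varepsilon_j\downarrow0$, then $\{e^{tH}:t\in\mathbb R\}$ is simulable.*

*Proof.* (a) Group the monomials by their value at $z$. By the Vandermonde determinant, the coefficients sum to zero in each group with nonzero value. A monomial with value $\lambda$ at $z$ has value $\varphi(\lambda)$ at $\varphi(z)$.

(b) By Cayley–Hamilton, $(M^{-1})^{\otimes m}$ is a linear combination of the $(M^s)^{\otimes m}$ with $s\ge1$. Use Lemma 4(c).

(c) Apply (a) to the eigenvalues, with $\varphi(z)=|z|^t$. The $t$-th power therefore lies in the Zariski closure of the positive integer powers.

(d) For $t>0$ we have $X_j^{\lfloor t/\varepsilon_j\rfloor}\to e^{tH}$. Use Lemma 4(a,c), and then (b) for negative $t$. ∎

## 3. Hardness with unbounded degree

For an algebraic matrix $J$ indexed by $X\times Y$, let $Z_J$ be its partition function, without vertex weights, on bipartite multigraphs with specified sides. The next lemma is essentially the hardness theorem of Bulatov and Grohe [BG]. We prove it in our stronger sense of hardness.

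**Lemma 6.** *If $|J|$ is not block-rank-one, then $Z_J$ is hard.*

*Proof.* On $\mathbb C^X\oplus\mathbb C^Y$ with the standard form, let $\mathcal T=\{J,\sum_xe_x^{\otimes3},\sum_ye_y^{\otimes3}\}$. A network joining an $X$-leg to a $Y$-leg has value zero. Any other closed network becomes an instance of $Z_J$ when its equality tensors are merged into vertices. So $\operatorname{Holant}(\mathcal T)\preceq Z_J$.

View tensors as functions. By Lemma 4(b) we may multiply simulable functions, identify variables and sum variables out. By Lemma 4(c) for the pointwise product and Lemma 5(a), we may apply $z\mapsto|z|^t$, with $0\mapsto 0$, entrywise to a simulable set. This gives moduli, reciprocals of positive entries, and indicators of supports.

If $f(p,x)\ge0$ is simulable, then so is the set of functions $f(p,x)^k/\sum_yf(p,y)^k$, where $0/0=0$. Taking the support of the limit, we obtain the indicator of $f(p,x)=\max_yf(p,y)>0$. Call it $\operatorname{argmax}_xf$.

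Let $C(x,x')$ be the cosine of the angle between rows $x,x'$ of $|J|$, or $0$ if either row vanishes. This function is simulable. It equals 1 exactly for proportional nonzero rows, and it depends only on the proportionality classes. By hypothesis, its largest value $\theta$ below 1 is positive. From $\lim_k C^{\circ k}$ we obtain $\nu(x)=1/|\text{class of }x|$, with $\nu=0$ on zero rows. Define
$$B_{s,t}(x)=\operatorname{argmax}_x\,C(s,x)C(t,x),$$
$$\mathrm{NAE}_{s,t}(x,y,z)=\operatorname{argmax}_{x,y,z}\frac{B_{s,t}(x)B_{s,t}(y)B_{s,t}(z)}{C(x,y)C(y,z)C(x,z)}.$$

Suppose $C(s,t)=\theta$. Then $C(s,x)C(t,x)$ equals $\theta$ on the classes of $s$ and $t$, and is at most $\theta^2$ elsewhere. So $B_{s,t}$ selects these two classes, which we read as false and true. As $\theta^{-2}>1$, the function $\mathrm{NAE}_{s,t}$ is the not-all-equal relation on them. Negation is $\mathrm{NAE}(x,x,y)$, and
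$$x\vee y\vee z\iff\exists u\ \ \mathrm{NAE}(x,y,u)\wedge \mathrm{NAE}(\neg u,z,s).$$
Taking supports gives a simulable $0/1$ function for each type of clause.

Given a 3-CNF formula, use one global pair $s,t$, the function $B_{s,t}$ on each formula variable, the clause functions, and $\nu$ on every variable. Multiply by a fixed polynomial in $C(s,t)$ that is 1 at $\theta$ and 0 at the other values of $C$. The result is a linear combination of $O(1)$ networks of linear size. Its value is the number of satisfying assignments times the number of ordered pairs of classes with cosine $\theta$. Apply Lemma 4(d). ∎

## 4. Degree three

The proofs in [DG, GCD] copy a spin along a wire after thickening edges until a certain matrix becomes nonsingular. Thickening raises the degree. We instead construct new spins that can be copied: the minimal central projections of an operator algebra.

Closures of groups generated by gadgets also appear in recent Holant work, such as [Li]. Step 3 below borrows from quantum Markov semigroups the description of a fixed space as a commutant [Fr].

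**Proposition 7.** *Let $U$ be a real Euclidean space of dimension at least 2. Let $P$ be a positive definite operator whose largest eigenvalue is simple, with unit eigenvector $v$. Let $T$ be a real symmetric 3-tensor such that $S=T(v,\cdot,\cdot)$ is positive definite. If $P$ and $T$ are algebraic, then $\operatorname{Holant}(P,T)$ is hard.*

*Proof.* Let $\mathfrak g_k$ be the set of real operators $H$ on $U^{\otimes k}$ for which $\{e^{tH}:t\in\mathbb R\}$ is simulable. Lemma 5(d), applied to products and group commutators, shows that $\mathfrak g_k$ is a real Lie algebra.

Membership is preserved by adding idle wires and by conjugating one wire by $P$. By Lemma 5(d) it is also preserved by any rewiring that sends the identity to the identity. Examples are permuting wires, transposing one wire, and the maps $X\otimes Y\mapsto X^{\mathsf T}Y$ and $X\otimes Y\mapsto XY^{\mathsf T}$.

**Step 1: a two-wire interaction.** Scale $P$ so that its eigenvalues are $1=\lambda_0>\lambda_1\ge\lambda_2\ge\cdots$, and let $p$ be the multiplicity of $\lambda_1$. Choose an algebraic orthonormal eigenbasis $u_0=v,u_1,\dots$.

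Applying $\lim_sP^s=vv^{\mathsf T}$ to $T$ with two legs joined gives $(\operatorname{tr}S)v$. Thus $v$, $S$ and the real powers of $S$ are simulable. Put
$$L_i=S^{-1/2}\,T(u_i,\cdot,\cdot)\,S^{-1/2}.$$
These operators are symmetric, and $L_0=I$. They are linearly independent because $T(u,v,\cdot)=Su$.

Join two copies of $T$ through $P^s$ and put $S^{-1/2}$ on the four free legs. This gives the simulable family
$$R_s=\sum_i\lambda_i^s\,L_i\otimes L_i=I+\lambda_1^s\,h+o(\lambda_1^s),\qquad h=\sum_{i=1}^pL_i\otimes L_i .$$
Hence $h\in\mathfrak g_2$.

**Step 2: an interaction commuting with $P$.** We first find
$$H=\sum_\alpha X_\alpha\otimes M_\alpha$$
in $\mathfrak g_2$ or $\mathfrak g_3$, with algebraic $X_\alpha$ acting on the first wire, such that:

- $I$ and the $M_\alpha$ are linearly independent;
- $\mathcal K=\operatorname{span}\{X_\alpha\}$ is closed under transposition, commutes with $P$, and contains a nonscalar operator.

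If $L_1,\dots,L_p$ commute with $P$, take $H=h$.

Otherwise, decompose $\operatorname{End}U$ into eigenspaces of conjugation by $P$. There is a positive eigenvalue $\mu\ne1$ for which the $\mu$-components $N_i$ of $L_1,\dots,L_p$ are not all zero. The $\mu^{-1}$-components are $N_i^{\mathsf T}$. Since $\mathfrak g_2$ is invariant under this conjugation on the first wire, it contains $\sum N_i\otimes L_i$ and $\sum N_j^{\mathsf T}\otimes L_j$. Place them on wires $(1,2)$ and $(1,3)$ and take the commutator:
$$H=\sum_{i,j=1}^p[N_i,N_j^{\mathsf T}]\otimes L_i\otimes L_j\in\mathfrak g_3 .$$
The operators $[N_i,N_j^{\mathsf T}]$ commute with $P$, and transposition exchanges $i$ and $j$. A nonzero $N_i$ is similar to $\mu N_i$, so it is nilpotent and therefore not normal. Then $[N_i,N_i^{\mathsf T}]$ is nonzero and traceless. So $H$ has the required properties.

Now set $H'=\sum X_\alpha\otimes I\otimes M_\alpha$ and $H''=\sum I\otimes X_\alpha\otimes M_\alpha^{\mathsf T}$. Let $\tau$ be the normalized trace over the last factor, and let $F(s,t)=\tau(e^{sH'}e^{tH''})$. Near the origin,
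$$F(s,t)\,F(s,0)^{-1}F(0,t)^{-1}$$
is an analytic simulable family that equals $I$ on both axes. Its $st$-coefficient is
$$\sum_{\alpha,\beta}c_{\alpha\beta}\,X_\alpha\otimes X_\beta,\qquad c_{\alpha\beta}=\tau(M_\alpha M_\beta^{\mathsf T})-\tau(M_\alpha)\tau(M_\beta).$$
Letting $s=t\to0$ shows that this coefficient lies in $\mathfrak g_2$.

The matrix $(c_{\alpha\beta})$ is the Gram matrix of the traceless parts of the $M_\alpha$, so it is positive definite. Factoring it gives real operators $K_i$ spanning $\mathcal K$ with
$$\sum_iK_i\otimes K_i\in\mathfrak g_2. \tag{2}$$

**Step 3: a spin that can be copied.** Identify $U\otimes U$ with $\operatorname{End}U$, so that $X\otimes Y$ acts by $M\mapsto XMY^{\mathsf T}$. Then $d_i=K_i\otimes I-I\otimes K_i^{\mathsf T}$ is the map $M\mapsto[K_i,M]$. By (2) and rewiring,
$$\Lambda=\sum_id_i^{\mathsf T}d_i=\sum_i\big(K_i^{\mathsf T}K_i\otimes I+I\otimes K_iK_i^{\mathsf T}-K_i^{\mathsf T}\otimes K_i^{\mathsf T}-K_i\otimes K_i\big)\in\mathfrak g_2.$$
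Hence $E=\lim_{t\to\infty}e^{-t\Lambda}$ is simulable. It is the orthogonal projection onto the commutant of $\mathcal K$.

The unital complex algebra $\mathcal A$ generated by $\mathcal K$ is closed under adjoints. So there is an orthogonal decomposition $U_{\mathbb C}=\bigoplus_aV_a\otimes W_a$ in which $\mathcal A$ and its commutant are
$$\mathcal A=\bigoplus_a\operatorname{End}(V_a)\otimes I,\qquad\mathcal A'=\bigoplus_aI\otimes\operatorname{End}(W_a).$$
Let $Q_a$ project onto the $a$-th summand, and let $n_a=\dim V_a$. The $Q_a$ are the minimal central idempotents of $\mathcal A$, so they are algebraic.

Let $(B_k)$ be the orthonormal basis of $\mathcal A'$ consisting of the operators $n_a^{-1/2}I\otimes e_{ij}$, where $e_{ij}$ runs over the matrix units of $W_a$. Then $E(M)=\sum_kB_k\operatorname{tr}(B_k^*M)$. Permuting the four legs of $E$ gives the map $\Psi(M)=\sum_kB_kMB_k^*$.

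For $M\in\mathcal A'$, the matrix units give $\Psi(M)=\sum_an_a^{-2}\operatorname{tr}(Q_aM)Q_a$. Since $Q_a\in\mathcal A'$, the same formula gives $\Psi(E(M))$ for every $M$. Thus $\sum_an_a^{-2}Q_a\otimes Q_a$ is simulable.

Multiplying its two factors gives $\sum_a n_a^{-2}Q_a$, whose inverse removes the coefficients. So the first tensor below is simulable. Tracing out one of its factors and inverting gives the second:
$$\Theta=\sum_aQ_a\otimes Q_a,\qquad \Xi=\sum_a\frac{Q_a}{\operatorname{tr}Q_a}.$$

Let $\Phi$ be any simulable algebraic operator on $\operatorname{End}U$, and put $J(a,b)=\operatorname{tr}(Q_a\Phi(Q_b))$. Two copies of $\Theta$ and one of $\Phi$ give the two-wire operator $\sum_{a,b}J(a,b)\,Q_a\otimes Q_b$.

Given a bipartite multigraph $G$, take a closed wire carrying $\Xi$ for each vertex. For each edge, apply this two-wire operator to the wires of its endpoints. The $Q_a$ are mutually orthogonal projections, so the value of the network is $Z_J(G)$. Hence
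$$Z_J\preceq\operatorname{Holant}(P,T). \tag{3}$$

**Step 4: a hard interaction.** We claim that one of $S,L_1,L_2,\dots$ fails to commute with some $Q_a$.

The algebra $\mathcal A$ commutes with $P$, so it preserves the line $\mathbb Cv$. In particular $Q_av=v$ for some $a$. If the claim fails, this $Q_a$ commutes with every $T(u,\cdot,\cdot)$. It therefore fixes every vector $T(u,v,\cdot)=Su$, so $Q_a=I$. Then $\mathcal A=\operatorname{End}(V_a)\otimes I$ has an invariant line, which forces $n_a=1$. This contradicts the existence of a nonscalar operator in $\mathcal K$.

If $S$ fails to commute, take $\Phi=S^\varepsilon\otimes S^\varepsilon$ with rational $\varepsilon>0$. Otherwise take $\Phi=R_s$. In terms of the Hilbert–Schmidt norm, respectively,
$$J(a,b)=\|Q_aS^\varepsilon Q_b\|^2\qquad\text{or}\qquad J(a,b)=\sum_i\lambda_i^s\|Q_aL_iQ_b\|^2 .$$
For every parameter value, $J$ is symmetric and nonnegative and has a positive off-diagonal entry. As $\varepsilon\to0$ or $s\to\infty$, it tends to $\operatorname{diag}(\operatorname{tr}Q_a)$. So for a suitable fixed parameter, $J$ has a nonsingular $2\times2$ submatrix with positive entries. Lemma 6 and (3) finish the proof. ∎

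### Proof of Theorem 3

We may assume that $\ell\ge2$ is even. Put
$$\tilde A_{xy}=\sqrt{w_xw_y}\,A_{xy},\qquad B=\tilde A^{\ell},\qquad r_x=w_x^{-1/2}Be_x.$$
A path with $2\ell$ edges has signature $\langle r_x,r_y\rangle$. On $U=\operatorname{im}B$, define
$$P=\sum_xw_x\,r_x^{\otimes2}=B^2,\qquad T=\sum_xw_x\,r_x^{\otimes3}.$$
A closed network over $\{P,T\}$ has value $Z_{A,w}(G)$, where $G$ is obtained by replacing each edge of the network by a path with $2\ell$ edges. This $G$ is simple and bipartite, has maximum degree at most 3, and has girth at least $2\ell$. It suffices to show that $\operatorname{Holant}(P,T)$ is hard.

The matrix $B$ is nonnegative and positive semidefinite. Apart from zero rows, it is a direct sum of irreducible blocks $B_c$. Correspondingly, $U$, $P$ and $T$ are direct sums of $U_c$, $P_c$ and $T_c$. By Perron–Frobenius, $P_c$ has a simple largest eigenvalue with a positive unit eigenvector $v_c$. Also
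$$S_c=T_c(v_c,\cdot,\cdot)=\sum_{x\in c}w_x\langle r_x,v_c\rangle\,r_x\otimes r_x$$
is positive definite on $U_c$.

Some $U_c$ has dimension at least 2. Indeed, $\tilde A$ has nonproportional rows $x,x'$ with overlapping supports. Then $B_{xx'}>0$, and $Be_x,Be_{x'}$ are independent because $\ker B=\ker\tilde A$.

A connected closed network $G$ has value $\sum_cZ_c(G)$, where $Z_c$ is its value over $\{P_c,T_c\}$. The terms with $\dim U_c=1$ are trivial to compute and subtract. So assume that every $U_c$ has dimension at least 2. By Proposition 7, it remains to isolate one $Z_c$ on connected networks.

Let $\mathcal Y$ be the algebra spanned by the values of connected two-leg networks. Let $\mathcal I$ be the set of $c$ maximizing the largest eigenvalue of $P_c$. The projection $\Pi=\bigoplus_{c\in\mathcal I}v_cv_c^{\mathsf T}$ is a polynomial in $P$. So for any linear combination $\eta=\bigoplus_c\eta_c$ of connected one-leg networks,
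$$T(\Pi\eta,\cdot,\cdot)=\bigoplus_{c\in\mathcal I}\langle\eta_c,v_c\rangle S_c\in\mathcal Y. \tag{4}$$

Taking $\eta$ to be $T$ with a loop gives $Y=\bigoplus_{\mathcal I}t_cS_c$, where $t_c=\operatorname{tr}S_c>0$. Its inverse $Y^-$ on these blocks is a polynomial in $Y$, so $Y^-\in\mathcal Y$.

Now insert into one edge of a connected closed network $G$ both $Y^-$ and a node $T$ with a free leg. The resulting $\eta$ satisfies $\langle\eta_c,v_c\rangle=Z_c(G)/t_c$ for $c\in\mathcal I$. Multiplying (4) by $Y^-$ gives
$$\bigoplus_{c\in\mathcal I}t_c^{-2}Z_c(G)\,I_{U_c}\in\mathcal Y .$$

Call $c,c'\in\mathcal I$ equivalent if $t_c^{-2}Z_c=t_{c'}^{-2}Z_{c'}$ on all connected closed networks. Since $\mathcal Y$ contains $YY^-=\bigoplus_{\mathcal I}I_{U_c}$, Lagrange interpolation shows that it contains the projection onto the blocks of one equivalence class. Inserting this fixed element into an edge of the input computes a fixed positive multiple of $Z_c$, using $O(1)$ queries of linear size. ∎

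## 5. Balanced models are tractable

We follow the variable elimination of Cai and Chen [CC]. The derivation of a Mal'tsev operation follows ideas of [DR, LM].

A *Mal'tsev operation* is a map $m:D^3\to D$ with $m(a,b,b)=m(b,b,a)=a$. A *representation* of $R\subseteq D^n$ is a subset $R'$ with the following property: whenever two tuples of $R$, possibly equal, agree before position $i$ and have entries $a,b$ there, some two tuples of $R'$ do the same. A representation can be pruned to $O(n)$ tuples.

We use the theorem of Bulatov and Dalmau [BD]. If $R$ is invariant under a Mal'tsev operation $m$ on a fixed finite set, then $R'$ generates $R$ under $m$. Moreover, from $R'$ one can compute in polynomial time a representation of the tuples of $R$ satisfying a further $m$-invariant constraint of bounded arity.

Singletons are $m$-invariant, so this also tests membership in $R$. Truncating the tuples of $R'$ represents the projection of $R$ onto an initial segment of coordinates.

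**Structure.** Let the model be balanced. In each arity, let $\mathcal C$ be the real Zariski closure of the set of signatures. Its members satisfy (1). It is closed under products, permuting and identifying variables, adding dummy variables, and weighted summation, because these are polynomial operations that preserve signatures.

Applying Lemma 5(a) to $(g,\bar g)$ shows that $\mathcal C$ is closed under conjugation and under taking indicators of supports. Thus the supports of its members are closed under conjunction and projection. By (1) they are *rectangular*: a support containing $(x,y)$, $(x',y)$ and $(x,y')$ contains $(x',y')$.

Consider the set of ternary operations preserving all these supports, as a relation with coordinates indexed by $D^3$. It is a conjunction of supports, and finitely many conjuncts suffice, so it is itself a support. Project it onto two groups of coordinates: all $(a,a,b)$, and all $(a,b,b)$ with $a\ne b$. On these groups the three projection operations have the value patterns $(a;a)$, $(a;b)$ and $(b;b)$. Rectangularity supplies the pattern $(b;a)$. This is a Mal'tsev operation $m$ preserving every support.

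For $g(x,z)\in\mathcal C$, with $z$ a single variable, the Gram matrix
$$G(x,x')=\sum_zw_z\,g(x,z)\overline{g(x',z)}$$
belongs to $\mathcal C$. By (1), either $G(x,x')=0$ or $|G(x,x')|^2=G(x,x)G(x',x')$. So nonzero rows of $g$ are orthogonal or proportional, and they form at most $q$ proportionality classes. The relation of being nonzero and proportional is the support of $G$, so it is $m$-invariant.

**Algorithm.** For an instance with $n$ variables, let $g_n$ be the product of the constraints and let $g_{t-1}(x)=\sum_zw_zg_t(x,z)$. Each $g_t$ is a signature, and $g_0=Z$. For $t=n,\dots,1$ we construct a representation of $\operatorname{supp}g_t$ and a procedure for evaluating $g_t$. For $t=n$ this is immediate from [BD].

Suppose we have both for some $t\ge2$. Let $R$ be the set of $x$ for which the row $g_t(x,\cdot)$ is nonzero. Truncation gives a representation $R'$ of $R$. Let $b(x)$ be that row, scaled so that its first nonzero entry is 1, and let $B=b(R)$. Then $|B|\le q$, and $m$ induces a Mal'tsev operation on $B$ for which $b$ is a homomorphism.

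Since $R'$ generates $R$, we find $B$ and its operation by evaluating $b$ on $R'$ and closing under $m$, keeping one preimage of each value. Add these preimages to $R'$. Then $\{(x,b(x)):x\in R'\}$ represents the invariant relation
$$\hat R=\{(x,b(x)):x\in R\},$$
because its last coordinate is determined by the others. To apply [BD], work on $D\sqcup B$, which has at most $2q$ elements. On mixed triples $(a,a',a'')$, let the operation return $a''$ if $a=a'$, and $a$ otherwise.

The set $B^+=\{\beta\in B:\sum_zw_z\beta_z\ne0\}$ equals $b(\operatorname{supp}g_{t-1})$, so it is invariant. Restricting the last coordinate of $\hat R$ to $B^+$ and truncating gives a representation of $\operatorname{supp}g_{t-1}$.

To evaluate $g_{t-1}(x)$, use at most $q$ membership tests in $\hat R$. Either $x\notin R$ and the value is zero, or we find $\beta=b(x)$. In that case
$$g_{t-1}(x)=g_t(x,z_0)\sum_zw_z\beta_z,$$
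where $z_0$ is the first nonzero position of $\beta$. This makes only one recursive call. All numbers have polynomial bit length in a fixed number field. Hence $Z=\sum_zw_zg_1(z)$ is computed in polynomial time. ∎

## 6. Imbalance has a witness of low degree

Two domain elements are *twins* if replacing one by the other in any argument of any $f\in\mathcal F$ never changes its value. Merging twins and adding their weights preserves all signatures. An *automorphism* is a permutation of the domain preserving $w$ and every $f$. Signatures are invariant under automorphisms.

The next lemma is a converse with a degree bound. The use of invariant theory for partition functions follows work such as [DGLRS].

**Lemma 8.** *In a twin-free model with a domain $\Omega$ of size $n$, every automorphism-invariant function $\psi:\Omega^k\to\mathbb C$ is a linear combination of signatures of gadgets of maximum degree at most $2n$.*

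*Proof.* We use three standard facts about $GL(V)$.

1. If an orbit is not closed, some one-parameter subgroup drives a given point of it to a limit outside it (Hilbert–Mumford; see [Ke]).
2. An equivariant regular map from a closed orbit to a finite-dimensional rational module extends to an equivariant polynomial map on the ambient space. This follows from complete reducibility [GW].
3. Polynomial invariants of a list of tensors are spanned by complete contractions (the first fundamental theorem [GW]).

Let $W\subseteq\mathbb C^\Omega$ be spanned by the functions obtained from members of $\mathcal F$ by fixing all arguments but one. Let $V=W^*$, and let $\epsilon_x\in V$ be evaluation at $x$. The $\epsilon_x$ are distinct and span $V$. An $r$-ary $f\in\mathcal F$ lies in $W^{\otimes r}$. Put
$$m_d=\sum_xw_x\,\epsilon_x^{\otimes d},\qquad\omega=\big((f)_{f\in\mathcal F},m_1,\dots,m_{2n}\big).$$

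*The orbit of $\omega$ is closed.* Let a one-parameter subgroup act by $t^j$ on $V_j$, where $V=\bigoplus V_j$, and let $W=\bigoplus W_j$ be the dual decomposition. Suppose that $\omega$ has a limit as $t\to0$.

If $\phi\in W_j$ with $j<0$, then
$$\sum_xw_x\phi(x)^d=\langle m_d,\phi^{\otimes d}\rangle=0\qquad(1\le d\le n).$$
Positivity of $w$ and the Vandermonde determinant force $\phi=0$. So only $j\ge0$ occur. The subgroup acts on $W_j$ by $t^{-j}$, so $f$ has a limit only if $f\in W_0^{\otimes r}$. Hence $W=W_0$, and the subgroup is trivial. Fact 1 applies.

*The stabilizer $H$ of $\omega$ is finite and acts by automorphisms.* For $\gamma\in H$, the measure $\sum_xw_x\delta_{\epsilon_x}$ and its image under $\gamma$ agree on polynomials of degree at most $2n$. Together they are supported on at most $2n$ points, so they are equal. Thus $\gamma$ permutes the spanning vectors $\epsilon_x$, preserving $w$ and every $f$.

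By interpolation, choose a polynomial $p$ on $V^k$, of degree less than $n$ in each vector argument, with $p(\epsilon_{x_1},\dots,\epsilon_{x_k})=\psi(x)$. Average it over $H$, which does not change these values. Then $\gamma\omega\mapsto\gamma p$ is a well-defined equivariant regular map on the closed orbit $GL(V)/H$.

By facts 2 and 3, $p(u_1,\dots,u_k)$ is a linear combination of complete contractions of copies of the $f$, the $m_d$, and fewer than $n$ copies of each $u_i$. At $u_i=\epsilon_{x_i}$, such a contraction is a gadget signature. Copies of $f$ are constraints, a copy of $m_d$ is an internal variable of degree $d$, and the copies of $u_i$ form terminal $i$. ∎

**Corollary 9.** *Balance is decidable. Every unbalanced model has a gadget violating (1) with maximum degree at most $2q^6$, at most $q^2$ row terminals, and at most $q^2$ column terminals.*

*Proof.* We merge terminals and pass to a tensor power, as in [DR, LM]. In a violation of (1), identify row terminals with the same pair $(x_i,x_i')$, and likewise for columns. The violation persists, with at most $q^2$ terminals on each side.

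Form the model on $D^6$ with product weights and functions $f\otimes f\otimes f\otimes\bar f\otimes f\otimes\bar f$. A gadget with signature $g$ in the original model has signature $g\otimes g\otimes g\otimes\bar g\otimes g\otimes\bar g$ in this one. So (1) says that the latter signature agrees on two explicit tuples over $D^6$.

Merge twins. By Lemma 8, some gadget separates the two tuples if and only if they lie in different automorphism orbits. In that case a gadget of maximum degree at most $2q^6$ separates them. There are finitely many pairs of tuples and permutations to test. ∎

## 7. Proofs of Theorems 1 and 2

Tractability and decidability have been proved. Fix an unbalanced model and a gadget from Corollary 9. View its signature $g$ as a matrix on $X\times Y$, where $X$ and $Y$ are powers of $D$ carrying the product weights.

### Families closed under conjugation

Split each terminal of degree $d$ into $d$ terminals of degree 1. Up to repeated rows and columns, the old matrix is a submatrix of the new one, so (1) still fails. Keep the notation $g,X,Y$.

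Glue the gadget to its conjugate along the terminals. The result has signature $M=|g|^{\circ2}$, and its terminals have degree 2. Apply Theorem 3 to
$$\begin{pmatrix}0&M\\M^{\mathsf T}&0\end{pmatrix}$$
with the product weights. On a connected bipartite graph, this partition function is a sum of two terms, one for each choice of the row side. Each term is the value of an instance of the original model, obtained by replacing vertices by tuples of variables and edges by the glued gadget. Former terminals have degree at most 6, and all other variables have degree at most $2q^6$. ∎

### Theorem 2(a)

Assume $\ell\ge3$. We first subdivide the witness, using the connector idea of [LS].

In the model on $D^6$, the edge matrix $A'$ is Hermitian. Let $W'$ be its diagonal weight matrix, and let $B=W'^{1/2}A'W'^{1/2}$. A directed path with $j$ edges has signature $W'^{-1/2}B^jW'^{-1/2}$. Since $B$ is diagonalizable, it is a linear combination of its powers $B^j$ with $j\ge\ell$.

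Expand every edge of the witness in this way. Some term still separates the two tuples from the proof of Corollary 9. So we may assume that every edge of the witness has been replaced by a directed path of length at least $\ell$. The new vertices have degree 2.

Reversing all edges conjugates a signature, so the preceding reduction applies. Every cycle of the underlying graph of a resulting instance contains a whole subdivided edge. The girth is therefore at least $\ell$. ∎

### Arbitrary complex families

Here we adapt the cycle construction of [DG, GCD] and the Vandermonde transfer argument of [CG].

Keep the unsplit gadget of Corollary 9, so that $|X|,|Y|\le k:=q^{q^2}$. A bipartite multigraph of maximum degree $d$ with edge matrix $g$ gives an instance of the model of maximum degree at most $2q^6d$. It suffices to prove hardness for $g$ with $d$ bounded in terms of $k$. Our graphs will have no isolated vertices, so we delete the zero rows and columns.

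Group the rows of $g$ into proportionality classes $\xi$, and the columns into classes $\eta$. Write
$$g(x,y)=\alpha_x\beta_y\,h(\xi,\eta)\qquad(x\in\xi,\ y\in\eta).$$
The rows of $h$ are pairwise nonproportional, as are its columns, and $|h|$ is not block-rank-one. For a second triple $(\alpha',\beta',h')$ of the same shape, define
$$u_j(\xi)=\sum_{x\in\xi}w_x(\alpha_x\alpha_x')^j,\qquad u_j(\eta)=\sum_{y\in\eta}w_y(\beta_y\beta_y')^j,$$
$$G(\xi,\xi')=\sum_\eta u_1(\eta)\,h(\xi,\eta)\,h'(\xi',\eta),\qquad R_X(\xi,\xi')=\big(G(\xi,\xi')\,G(\xi',\xi)\big)^k.$$
Define $R_Y$ in the same way for columns. Consider the following polynomial in the second triple:
$$\det R_X\cdot\det R_Y\cdot\prod_\xi u_{2k}(\xi)u_{2k+1}(\xi)\cdot\prod_\eta u_{2k}(\eta)u_{2k+1}(\eta). \tag{5}$$

At $(\bar\alpha,\bar\beta,\bar h)$, all the $u_j$ are positive, and $G$ is the Gram matrix of at most $k$ pairwise nonproportional vectors $\rho_\xi$. For each $\xi$, some product of $k$ linear forms vanishes on the other vectors but not on $\rho_\xi$. So the tensors $\rho_\xi^{\otimes k}\otimes\bar\rho_\xi^{\otimes k}$ are independent, and their Gram matrix $R_X$ is nonsingular. The same holds for $R_Y$.

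Thus (5) is nonzero at the conjugate triple. By Lemma 5(a), it is nonzero at $(\alpha^{\circ t},\beta^{\circ t},h^{\circ t})$ for some $t\ge1$. We may take $t$ to be at most the number of monomials of (5), which is bounded in terms of $k$. Fix this triple. It describes $t$ parallel edges.

Join row vertices $x,x'$ through a new column vertex, with one edge to $x$ and $t$ edges to $x'$. The signature is $\alpha_x\alpha'_{x'}G(\xi,\xi')$. A *link* consists of $k$ such connections in each direction. Its signature is
$$(\alpha_x\alpha_x')^k(\alpha_{x'}\alpha'_{x'})^k\,R_X(\xi,\xi').$$
Column links are defined in the same way.

On the space with basis $\{e_\xi\}\cup\{e_\eta\}$ and bilinear form $R_X\oplus R_Y$, consider the tensors
$$N_X=\sum_\xi u_{2k}(\xi)\,e_\xi^{\otimes2},\qquad N_Y=\sum_\eta u_{2k}(\eta)\,e_\eta^{\otimes2},$$
$$E=\sum_{\xi,\eta}u_{2k+1}(\xi)\,u_{2k+1}(\eta)\,h(\xi,\eta)^{t+1}\;e_\xi^{\otimes2}\otimes e_\eta^{\otimes2}.$$

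A network joining a row leg to a column leg has value zero. Any other closed network is realized by a bipartite multigraph, as follows. A node $N_X$ or $N_Y$ is one vertex. A node $E$ is a row vertex and a column vertex joined by $t+1$ edges. Each contraction is a link. All degrees are at most $(2k+1)(t+1)$. It therefore suffices to show that $\operatorname{Holant}(N_X,N_Y,E)$ is hard.

As an operator on the row summand, $N_X$ is $\operatorname{diag}(u_{2k})R_X$. Its inverse on that summand is simulable by Lemma 5(b). Inserting this inverse between two legs changes their pairing from $R_X$ to the diagonal matrix $\operatorname{diag}(u_{2k})^{-1}$. The same holds for columns.

Given a bipartite multigraph without isolated vertices, take one node $E$ for each edge. At each vertex, join the corresponding pairs of legs cyclically using these diagonal pairings. The value is $Z_J$, where
$$J(\xi,\eta)=\frac{u_{2k+1}(\xi)}{u_{2k}(\xi)}\;h(\xi,\eta)^{t+1}\;\frac{u_{2k+1}(\eta)}{u_{2k}(\eta)}.$$
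The matrix $|J|$ is not block-rank-one. Lemmas 4(d) and 6 complete the proof of Theorem 1. ∎

### Theorem 2(b)

Assign the pairwise coprime numbers $6n+1$, $6n+2$, $6n+3$, $6n+5$ to the four elements $x\in\mathbb F_2^2$, and call them $p_x$. Let $c_0$ be the product of the first three. On $D=\{(x,j):j\in\mathbb Z/p_x\}$, which has size $24n+11$, define
$$A_{(x,j),(y,l)}=(-1)^{x\cdot y}\,e^{2\pi i(j/p_x-l/p_y)},\qquad w_{(x,j)}=1/p_x .$$
The matrix $A$ is Hermitian. At a vertex whose outdegree minus indegree is $c$, summing over $j$ gives 1 if $p_x\mid c$, and 0 otherwise.

If $|c|<c_0$, the set $\{x:p_x\mid c\}$ has 0, 1, 2 or 4 elements. It is therefore empty or an affine subspace. So on digraphs of maximum degree less than $c_0$, the partition function is zero or a sum of $(-1)^{Q}$ over an affine space, where $Q$ is a quadratic polynomial over $\mathbb F_2$. Such sums are computable in polynomial time [CCL13].

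Finally, take one internal vertex with $c_0$ outgoing edges to distinct terminals $(y_i,l_i)$. Exactly three values of $x$ survive. The signature has modulus 3 if $\sum_iy_i=0$, and modulus 1 otherwise. With one terminal indexing the rows, its modulus matrix contains $\left(\begin{smallmatrix}3&1\\1&3\end{smallmatrix}\right)$. So the model is unbalanced. ∎
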